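# Eigenvalues at zero Lyapunov exponent: the critical energy conjecture and the self-dual extended Harper's model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an analytic one-frequency Jacobi operator has no eigenvalue at any energy where its Lyapunov exponent vanishes. This holds for every irrational frequency. It holds for every phase if the hopping function has no zeros, and outside an explicit null set of phases otherwise. The critical energy conjecture of Avila, Jitomirskaya and Marx follows. For the self-dual extended Harper's model we remove the restriction on the phase in Han's theorem for all anisotropic and almost all isotropic couplings. For frequencies of bounded type we determine the point spectrum at all self-dual couplings and all phases. For generic frequencies we construct isotropic self-dual operators with nonzero hopping on every bond and pure point spectrum.

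## 1. Introduction

Write $\mathbb T=\mathbb R/\mathbb Z$, $e(x)=e^{2\pi ix}$ and $\|x\|=\operatorname{dist}(x,\mathbb Z)$. Let $\alpha$ be irrational, with continued fraction denominators $q_m$. Let $v:\mathbb T\to\mathbb R$ and $c:\mathbb T\to\mathbb C$ be real-analytic, with $c\not\equiv0$. On $\ell^2(\mathbb Z)$ consider
$$
(H_\theta u)_n=c(\theta+n\alpha)u_{n+1}+\overline{c(\theta+(n-1)\alpha)}\,u_{n-1}+v(\theta+n\alpha)u_n .
$$
Put
$$
D(x)=\begin{pmatrix}E-v(x)&-\overline{c(x-\alpha)}\\ c(x)&0\end{pmatrix},\qquad D_n(x)=D(x+(n-1)\alpha)\cdots D(x).
$$
The Lyapunov exponent is
$$
L(E)=\lim_{n\to\infty}\frac1n\int_{\mathbb T}\log\|D_n\|-\int_{\mathbb T}\log|c| .
$$

The *extended Harper's model* $H_{\lambda,\alpha,\theta}$ is the case
$$
v(x)=2\cos2\pi x,\qquad c(x)=\lambda_1e(-x-\tfrac\alpha2)+\lambda_2+\lambda_3e(x+\tfrac\alpha2).
$$
Its self-dual regime is $\mathrm{III}\cup\mathrm L_{\rm II}$, where
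$$
\mathrm{III}=\{\lambda_2>0,\ \lambda_1+\lambda_3\ge\max(1,\lambda_2)\},\qquad \mathrm L_{\rm II}=\{\lambda_2=1,\ 0\le\lambda_1+\lambda_3\le1\}.
$$
Let $\mathrm{III}_{\rm iso}=\mathrm{III}\cap\{\lambda_1=\lambda_3\}$. Jitomirskaya and Marx [JM] proved that $L=0$ on the spectrum throughout the self-dual regime, for every irrational $\alpha$. A phase $\theta$ is *$\alpha$-rational* if $2\theta\in\mathbb Z\alpha+\mathbb Z$.

### Previous results

* Avila, Jitomirskaya and Marx [AJM] excluded eigenvalues in the self-dual regime for almost every $\theta$. Outside $\mathrm{III}_{\rm iso}$ they did so for every $\theta$ that is not $\alpha$-rational. They also showed that eigenvalues can occur in $\mathrm{III}_{\rm iso}$ at $\alpha$-rational phases, because of the zeros of $c$.
* Han [H] excluded eigenvalues for all $\lambda\in\mathrm{III}$ and all $\theta$ that are not $\alpha$-rational.
* Jitomirskaya [J2] excluded eigenvalues for all $\theta$ at the coupling $\lambda=(0,1,0)$, the critical almost Mathieu operator.

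These proofs, and their unitary analogues [FOZ, YLZ], rely on dualities specific to the model. For general $c$ and $v$, the *critical energy conjecture* of [AJM] predicts that critical behavior, in the sense of Avila's global theory [A], forces purely singular continuous spectrum for almost every phase. Absence of absolutely continuous spectrum is known [AFK, AJM], so the problem is to exclude eigenvalues. To my knowledge, the general methods for doing so at critical energies were limited to null sets of frequencies or phases [G, JS].

### New results

Let $Z\subset\mathbb T$ be the finite zero set of $c$. Call $\theta$ *resonant* if, for some integer $R\ge1$,
$$
q_m\min_{|j|\le Rq_m}\operatorname{dist}(\theta+j\alpha,Z)\longrightarrow0\qquad(m\to\infty).\tag{1}
$$
If $Z=\emptyset$, no phase is resonant. The resonant set is invariant under $\theta\mapsto\theta\pm\alpha$ and contains $Z+\mathbb Z\alpha$. It is Lebesgue null by Fatou's lemma, since the left side of (1) is less than $\varepsilon$ on a set of measure at most $2\varepsilon(2R+1)\#Z$.

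**Theorem 1.** *Let $\alpha$ be irrational, let $\theta$ be non-resonant, and let $L(E)=0$. Then $H_\theta u=Eu$ has no nonzero solution with $u_n\to0$ as $|n|\to\infty$.*

In particular, a one-frequency Schrödinger operator with analytic potential has no eigenvalue in $\{L=0\}$, for any irrational frequency and any phase.

For $Z=\emptyset$, an energy is *critical* if $L(E)=0$ but the exponent of the phase-complexified cocycle does not vanish on any strip around the real axis.

**Corollary 2 (critical energy conjecture).** *If $Z=\emptyset$, then for every $\theta$ the spectral measures of $H_\theta$ are purely singular continuous on the set of critical energies. If $Z\neq\emptyset$, then for every non-resonant $\theta$ they are purely singular continuous on $\{L=0\}$.*

For the extended Harper's model, define
$$
\mathcal E(\alpha)=\Big\{\zeta\in\mathbb T:\ q_m\min_{|j|\le Rq_m}\|\zeta+j\alpha\|\to0\text{ for some }R\Big\}.
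$$
This is a Lebesgue-null subgroup of $\mathbb T$ containing $\mathbb Z\alpha$.

**Theorem 3.** *Let $\alpha$ be irrational and $\lambda\in\mathrm{III}\cup\mathrm L_{\rm II}$.*

**(a)** *If $\lambda\notin\mathrm{III}_{\rm iso}$, then $H_{\lambda,\alpha,\theta}$ has no eigenvalues for any $\theta$.*

**(b)** *Let $\lambda\in\mathrm{III}_{\rm iso}$ and let $\theta$ be $\alpha$-rational. Write $\lambda_2=-2\lambda_1\cos2\pi\varphi$ and $\zeta=\theta+\frac\alpha2-\varphi\in\mathbb T$.*

* *If $\zeta\notin\mathcal E(\alpha)$, there are no eigenvalues.*
* *If $\zeta\in\mathbb Z\alpha$, then $\{n:c(\theta+n\alpha)=0\}=\{n_1,n_2\}$ for some $n_1\le n_2$. The eigenfunctions span exactly $\ell^2(\{n:n_1<n\le n_2\})$.*

**(c)** *If $\alpha$ has bounded partial quotients, then $\mathcal E(\alpha)=\mathbb Z\alpha$, so the two cases in (b) are exhaustive.*

Together with Han's theorem, this determines the point spectrum at every self-dual coupling and every phase when $\alpha$ is of bounded type.

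For arbitrary $\alpha$, the condition $\zeta\in\mathcal E(\alpha)$ in (b) implies $2\varphi\in\mathcal E(\alpha)$. Hence, for each $\lambda_1=\lambda_3\ge\frac12$ and almost every $\lambda_2\in(0,2\lambda_1)$, no phase has an eigenvalue.

The only remaining case is $\zeta\in\mathcal E(\alpha)\setminus\mathbb Z\alpha$ in (b). We do not classify it, but we show that eigenvalues do occur there.

**Theorem 4.** *Fix a transcendental number $\lambda_1=\lambda_3>\frac12$. For every $\alpha$ in a dense $G_\delta$ set of irrationals, there is a dense set of $\lambda_2\in(0,2\lambda_1)$ for which $c(n\alpha)\ne0$ for all $n$ and $H_{\lambda,\alpha,0}$ has pure point spectrum.*

Thus non-resonance in Theorem 1 cannot be weakened to the condition that the orbit of $\theta$ avoids $Z$.

The proof of Theorem 1 uses no duality. Section 2 shows that, when $L(E)=0$, the largest Dirichlet solutions of lengths at most $2q_m$ and at most $Rq_m$ have comparable size. Section 3 shows that this is incompatible with a decaying solution.

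## 2. A doubling inequality

Fix $E$ with $L(E)=0$. Constants may depend on $c,v,E$, but never on $m$.

### Dirichlet solutions

The analytic function $|c|^2$ has only zeros of even order on $\mathbb R$. So it has a real-analytic square root $a:\mathbb R\to\mathbb R$, with $a(x+1)=\pm a(x)$. Multiplying $u_n$ by unimodular numbers turns $H_\theta u=Eu$ into
$$
a(z+n\alpha)u_{n+1}+a(z+(n-1)\alpha)u_{n-1}+v(z+n\alpha)u_n=Eu_n\tag{2}
$$
with $z=\theta$. Choose $h>0$ so that $a$ and $v$ are holomorphic near the strip $|\operatorname{Im}z|\le h$ and all zeros of $a$ there are real.

Let $(b_n(z))_{n\in\mathbb Z}$ be the solution of (2) with $b_0=0$ and $b_1=1/a(z)$. For $n\ge1$,
$$
b_n(z)=\frac{P_{n-1}(z+\alpha)}{\prod_{l=0}^{n-1}a(z+l\alpha)},\tag{3}
$$
where $P_0=1$ and $P_n(z)$ is the characteristic polynomial, evaluated at $E$, of the Jacobi matrix in (2) restricted to $[0,n-1]$. The function $|b_n|$ is $1$-periodic.

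Put $B(j,k;z)=b_{k-j}(z+j\alpha)$. Suppose the orbit of $z$ avoids the zeros of $a$, and let $f,g$ be solutions with $a(z+n\alpha)(f_ng_{n+1}-g_nf_{n+1})=1$. Then $B(j,k;z)=f_jg_k-g_jf_k$. Hence $B$ is antisymmetric in $(j,k)$, and every solution $u$ satisfies
$$
B(j,k;z)\,u_l=B(l,k;z)\,u_j+B(j,l;z)\,u_k\qquad(j,k,l\in\mathbb Z).\tag{4}
$$

**Lemma 5.** *For $0<|s|\le h$,*
$$
\limsup_{n\to\infty}\frac1n\log\sup_{x\in\mathbb R}|b_n(x+is)|\le C|s|.
$$

*Proof.* Let $I(s)=\int_0^1\log|a(x+is)|\,dx$. Given $\eta>0$, the hypothesis $L(E)=0$ lets us choose $N$ and $\delta>0$ with
$$
\frac1N\int_{\mathbb T}\log(\|D_N\|+\delta)<I(0)+\eta .
$$
Cut $D_n$ into blocks of length $N$ and use unique ergodicity of $x\mapsto x+N\alpha$. This gives $\sup_{\mathbb R}\|D_n\|\le e^{n(I(0)+2\eta)}$ for large $n$.

On the real line, $P_n$ is the upper left entry of $D_n$. On the whole strip, $|P_n|\le e^{Cn}$. By the three lines theorem,
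$$
\limsup_{n\to\infty}\frac1n\log\sup_x|P_n(x+is)|\le I(0)+C|s| .
$$
For $s\neq0$, the averages $\frac1n\sum_{l<n}\log|a(x+is+l\alpha)|$ converge uniformly to $I(s)$. Since $I$ is convex and even, $I(s)\ge I(0)$. Now apply (3). ∎

### Estimates at one scale

Let $q=q_m$ be large. We use two standard facts.

**(F1)** If $0<|l|<q$, then $\|l\alpha\|>1/(2q)$.

**(F2)** Any $q$ consecutive points of an orbit $x+l\alpha$ meet every closed arc of length $3/q$.

Define
$$
M(n)=\max_{1\le k\le n}\ \max_{\operatorname{Im}z=\pm1/q}|b_k(z)| .
$$
Taking $k=1$ shows that $M(n)$ is bounded below by a positive constant independent of $q$.

Let $\mathcal P_k\subset\mathbb R$ be the set of zeros of $\prod_{l=0}^{k-1}a(z+l\alpha)$, counted with multiplicity. By (F1), if $k\le Rq$, every interval of length $1/q$ contains at most $CR$ points of $\mathcal P_k$. If $Z=\emptyset$, all products over $\mathcal P_k$ below are empty.

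**Lemma 6.** *For each integer $R\ge1$ there is $C_R$ such that, for large $q$, $1\le k\le n\le Rq$ and $|\operatorname{Im}z|\le R/q$,*
$$
|b_k(z)|\le C_R\,M(n)\prod_{p\in\mathcal P_k,\ |z-p|<1/q}\frac1{q|z-p|}.
$$

*Proof.* First let $1/q\le|\operatorname{Im}z|\le R/q$. The function $b_k$ has no poles off the real line, and $|b_k|\le e^{Ck}$ on $\operatorname{Im}z=\pm h$. The three lines theorem between heights $1/q$ and $h$, or their negatives, gives
$$
|b_k(z)|\le M(n)^{1-\tau}e^{Ck\tau},\qquad 0\le\tau\le\frac{2R}{hq}.
$$
This is at most $C_RM(n)$, because $M(n)$ is bounded below.

Now let $|\operatorname{Im}z|\le1/q$. Put
$$
T(z)=\prod_{p\in\mathcal P_k}\pm\tanh\frac{\pi q(z-p)}4,
$$
with signs chosen so that the factors tend to $1$ as $|p|\to\infty$. Then $b_kT$ is holomorphic on this strip and has $1$-periodic modulus. On the boundary, $|T|=1$. The maximum principle gives $|b_kT|\le M(n)$.

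For $|\operatorname{Im}w|\le\pi/4$ we have both $|\tanh w|\ge C^{-1}\min(1,|w|)$ and $|\tanh w|\ge\tanh|\operatorname{Re}w|$. Together with the counting bound for $\mathcal P_k$, these give
$$
|T(z)|\ge C_R^{-1}\prod_{p\in\mathcal P_k,\ |z-p|<1/q}q|z-p| .\qquad∎
$$

The next proposition is the main estimate. Its proof iterates the Poisson formula (4), as in localization proofs such as [J1]. The difference is that we compare determinants with their actual maxima, rather than with $e^{nL}$.

**Proposition 7 (doubling).** *For each integer $R\ge2$ there is $C_R$ such that $M(Rq)\le C_RM(2q)$ for all large $q=q_m$.*

*Proof.* It suffices to bound $K=M(n+q)/M(n)$ in terms of $R$, where $n=Rq$ and $R\geq2$. Assume $K>1$. Then there are $k$ with $n<k\le n+q$ and $z_*$ with $\operatorname{Im}z_*=\pm1/q$ such that $|b_k(z_*)|=M(n+q)$.

By Lemma 6, the function
$$
f(t)=b_k(z_*+t/q)/M(n+q)
$$
is holomorphic on $|\operatorname{Im}t|<\frac12$ and bounded there by a constant depending on $R$. Also $|f(0)|=1$.

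There is $\delta_R>0$ such that every function with these properties satisfies $|f|\ge\delta_R$ on some segment $[0,3]+iy$ with $|y|\le\frac14$. Indeed, a sequence of counterexamples with $\delta_R\to0$ would have a subsequence converging to a nonzero holomorphic function, by Montel's theorem. The limit has no zero on one of these segments, which is a contradiction.

Choose such a $y$ and put $s=\operatorname{Im}z_*+y/q$. Then $\frac3{4q}\le|s|\le\frac5{4q}$. We consider (2) at the phase $z=is$.

Let $l\in\mathbb Z$. By (F2), there is $j$ with $q\le l-j<2q$ and
$$
j\alpha\in[\operatorname{Re}z_*,\operatorname{Re}z_*+3/q]\pmod1 .
$$
Therefore $|B(j,j+k;is)|\ge\delta_RM(n+q)$. Both $l-j$ and $j+k-l$ lie in $[1,n]$, so Lemma 6 gives
$$
|B(j,l;is)|+|B(l,j+k;is)|\le C_RM(n).
$$
By (4), every solution at phase $is$ satisfies
$$
|u_l|\le\frac{C_R'}K\max_{|l'-l|\le n}|u_{l'}|\qquad\text{for all }l\in\mathbb Z .
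$$

Apply this $N$ times to $u_l=b_l(is)$, starting from $l=1$. By Lemma 5 and the identity $|b_{-l}(z)|=|b_l(z-l\alpha)|$,
$$
0<|u_1|\le(C_R'/K)^N\exp\big((C|s|+o(1))Nn\big)\qquad(N\to\infty,\ q\text{ fixed}).
$$
Hence $K\le C_R'e^{C|s|n}\le C_R'e^{2CR}$. ∎

## 3. Proof of Theorem 1 and Corollary 2

Suppose that $u\neq0$ solves (2) with $z=\theta$ and that $u_n\to0$ as $|n|\to\infty$. Since $\theta$ is non-resonant, its orbit avoids $Z$. After shifting $\theta$ along its orbit, we may assume $u_0\ne0$. Write $q=q_m$ and $M=M(2q)$. The dependence of the objects below on $m$ is suppressed.

**Step 1. A test function with boundedly many zeros.**

Choose $1\le k_0\le2q$ and $z_*$ with $\operatorname{Im}z_*=\pm1/q$ and $|b_{k_0}(z_*)|=M$. By (F2), choose $0\le j_0<q$ with $\|\theta+j_0\alpha-\operatorname{Re}z_*\|\le\frac3{2q}$. Put
$$
f(t)=B(j_0,j_0+k_0;\theta+t/q)/M .
$$
Then $|f(t_*)|=1$ at some point $t_*$ with $|t_*|\le2$ and $|\operatorname{Im}t_*|=1$.

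For $p\in\mathcal P_{k_0}$ let $\xi_p=q(p-\theta-j_0\alpha)$, and put
$$
g(t)=f(t)\prod_{|\xi_p|\le5}(t-\xi_p).
$$
The number of factors is bounded. By Lemma 6, $g$ is holomorphic on $|t|<4$, and on this disc
$$
|g|\le C_0,\qquad |g|\le C_0|f|,\qquad \max_{|t|\le2}|g|\ge1,\tag{5}
$$
where $C_0$ depends only on $c,v,E$.

By the theorems of Montel and Hurwitz, there is an integer $d=d(C_0)$ with the following property. Every holomorphic function on $|t|<4$ satisfying the first and third inequalities in (5) has at most $d$ zeros in $|t|\le2$, counted with multiplicity.

**Step 2. Choice of scales.**

Set $N=d+5$ and $R=(d+6)^2$. Since $\theta$ is non-resonant, there are $\varepsilon\in(0,1)$ and infinitely many $m$ such that
$$
\operatorname{dist}(\theta+j\alpha,Z)\ge2\varepsilon/q\qquad(|j|\le Rq).
$$
We restrict to these $m$. For $0\le j<k\le Rq$, the function $t\mapsto B(j,k;\theta+t/q)$ is holomorphic on $|t|<2\varepsilon$. Lemma 6 and Proposition 7 give
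$$
|B(j,k;\theta+t/q)|\le C_1M\qquad(|t|\le\varepsilon,\ 0\le j<k\le Rq),\tag{6}
$$
with $C_1$ independent of $m$.

For $\nu=1,\dots,d+1$, use (F2) to choose an integer $l_\nu\in[\nu q,(\nu+1)q)$ and a real number $t_\nu$ with
$$
l_\nu\alpha\equiv t_\nu/q\pmod1,\qquad|t_\nu|\le\tfrac32 .
$$
Pass to a subsequence along which $g\to g_\infty$ locally uniformly and $t_\nu\to\tau_\nu$ for each $\nu$. By Step 1, $g_\infty$ has at most $d$ zeros in $|t|\le2$.

**Step 3. An approximate period.**

Suppose $g_\infty(\tau_\nu)\ne0$ for some $\nu$. Put $j=j_0+l_\nu$ and $k=j+k_0$, so that $q\le j<k\le Rq$. By (5),
$$
|B(j,k;\theta)|=M|f(t_\nu)|\ge\delta M
$$
for some fixed $\delta>0$ and all large $m$. Then (4) and (6) give
$$
|u_0|\le C_1\delta^{-1}(|u_j|+|u_k|)\to0,
$$
a contradiction.

So all $d+1$ points $\tau_\nu$ are zeros of $g_\infty$, and two of them coincide. Subtracting the corresponding integers $l_\nu$, we obtain an integer $Q$ and a real number $\sigma\neq0$ with
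$$
1\le Q\le(d+1)q,\qquad Q\alpha\equiv\sigma/q\pmod1,\qquad\sigma\to0 .
$$
By (F1), $Q\ge q$ for large $m$. For all integers $j,k,\nu$,
$$
|B(j-\nu Q,k-\nu Q;\theta)|=|B(j,k;\theta-\nu\sigma/q)| .\tag{7}
$$

**Step 4. Rescaling by $\sigma$.**

This step plays the role of Gordon's lemma [G], but it needs no rate in $\sigma\to0$. Let
$$
\mathcal F=\{(j,k):0\le j<Q,\ 1\le k-j\le NQ\}.
$$
These pairs satisfy $k\le Rq$, and $(j_0,j_0+k_0)\in\mathcal F$. For $0<r\le\varepsilon$ define
$$
\mu(r)=\frac1M\max_{(j,k)\in\mathcal F}\ \max_{|t|\le r}|B(j,k;\theta+t/q)| .
$$

By (6), $\mu(\varepsilon)\le C_1$. Some Taylor coefficient of $g_\infty$ at $0$ of order at most $d$ is nonzero. So Cauchy's inequality and (5) give $\mu(r)\ge\delta r^d$ for all $0<r\le\varepsilon$ and all large $m$, with $\delta>0$ independent of $r$ and $m$. Since $\sigma\to0$, for large $m$ we have
$$
\frac{\log\mu(\varepsilon)-\log\mu(|\sigma|)}{\log\varepsilon-\log|\sigma|}\le d+\frac12 .
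$$
By the three circles theorem, $\log\mu$ is a convex function of $\log r$. Therefore
$$
\mu(r)\le(r/|\sigma|)^{d+1/2}\mu(|\sigma|)\qquad(|\sigma|\le r\le\varepsilon).\tag{8}
$$

Put $M'=M\mu(|\sigma|)$. Choose $(j,k)\in\mathcal F$ attaining the maximum in $\mu(|\sigma|)$, and let
$$
F(\tau)=B(j,k;\theta-\sigma\tau/q)/M' .
$$
Then $\max_{|\tau|\le1}|F|=1$. By (8), $|F(\tau)|\le|\tau|^{d+1/2}$ for $1\le|\tau|\le\varepsilon/|\sigma|$. By the theorems of Montel and Liouville, along a further subsequence $F$ converges locally uniformly to a nonzero polynomial of degree at most $d$.

Consider $\nu\in\{1,\dots,N\}$. At most $d$ of these values are zeros of the limit polynomial. At most two satisfy $|j-\nu Q|<Q$, and at most two satisfy $|k-\nu Q|<Q$. Since $N=d+5$, some value remains. For this value put $j'=j-\nu Q$ and $k'=k-\nu Q$. By (7) and the definition of $\mathcal F$,
$$
Q\le|j'|,|k'|\le NQ,\qquad|B(j',k';\theta)|\ge\delta'M',\tag{9}
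$$
with $\delta'>0$ independent of $m$.

Let $0<|l|\le NQ$. The pair $(\min(0,l),\max(0,l))$ is the translate of a member of $\mathcal F$ by $-\kappa Q$, for some $0\le\kappa\le N$. By (7) and (8),
$$
|B(0,l;\theta)|\le M\mu(N|\sigma|)\le N^{d+1}M' .
$$
Combining this with (9) and (4), we obtain
$$
|u_0|\le\frac{N^{d+1}}{\delta'}\big(|u_{j'}|+|u_{k'}|\big)\to0 .
$$
This contradicts $u_0\ne0$ and proves Theorem 1. ∎

*Proof of Corollary 2.* Theorem 1 excludes atoms. If $Z=\emptyset$, the set of critical energies has Lebesgue measure zero, by [AFK] and its extension to Jacobi operators in [AJM].

If $Z\ne\emptyset$, the hopping $c(\theta+n\alpha)$ tends to zero along a subsequence in each direction. Deleting a summable set of bonds shows that $H_\theta$ is a trace class perturbation of a direct sum of finite matrices. Hence it has no absolutely continuous spectrum; this argument is due to Dombrowski [D]. ∎

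## 4. Proof of Theorem 3

Every eigenvalue satisfies $L(E)=0$, by [JM]. With $y=x+\alpha/2$,
$$
c(x)=\lambda_2+(\lambda_1+\lambda_3)\cos2\pi y+i(\lambda_3-\lambda_1)\sin2\pi y .
$$
In the self-dual regime, $c$ therefore has a zero only if $\lambda\in\mathrm{III}_{\rm iso}$ or
$$
\lambda_1\ne\lambda_3,\qquad\lambda_1+\lambda_3=\lambda_2\ge1 .\tag{10}
$$
In all other cases Theorem 1 gives (a). For the remaining cases we supplement Theorem 1 with duality arguments in the spirit of [AJM, H].

### Reflection and duality

Suppose $2\theta+\kappa\alpha\in\mathbb Z$ with $\kappa\in\mathbb Z$. Since $v$ is even and $c(-x)=\overline{c(x-\alpha)}$, the reflection $(Su)_n=u_{\kappa-n}$ commutes with $H_{\lambda,\alpha,\theta}$.

Let $u\in\ell^2$ be an eigenfunction, and put $\hat u(x)=\sum_nu_ne(nx)\in L^2(\mathbb T)$. Taking Fourier series gives, almost everywhere,
$$
\hat c(x)\hat u(x+\alpha)+\overline{\hat c(x-\alpha)}\,\hat u(x-\alpha)+2\lambda_2\cos(2\pi x)\,\hat u(x)=E\hat u(x),\tag{11}
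$$
where
$$
\hat c(x)=e(\theta)\big(\lambda_3e(-x-\tfrac\alpha2)+1+\lambda_1e(x+\tfrac\alpha2)\big).
$$
The set where $\hat u(x)=\hat u(x+\alpha)=0$ is invariant under the rotation, so it is null.

If $u,w$ are eigenfunctions with the same eigenvalue, (11) shows that
$$
J_{u,w}(x)=\hat c(x)\hat u(x+\alpha)\overline{\hat w(x)}-\overline{\hat c(x)}\,\hat u(x)\overline{\hat w(x+\alpha)}
$$
is invariant under the rotation. Hence it is almost everywhere constant.

### The case (10)

Phases that are not $\alpha$-rational are covered by [AJM, H]. So let $2\theta+\kappa\alpha\in\mathbb Z$, and suppose that there is an eigenfunction $u$. We may assume $Su=\pm u$, that is, $\hat u(-x)=\pm e(-\kappa x)\hat u(x)$.

Put $K(x)=\hat c(x)\hat u(x+\alpha)\overline{\hat u(x)}$. Since $\hat c(-x-\alpha)=e(2\theta)\overline{\hat c(x)}$, we have $K(-x-\alpha)=\overline{K(x)}$. But $2i\operatorname{Im}K=J_{u,u}$ is constant. Therefore $K$ is real.

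For almost every $x$, define
$$
y_n(x)=\hat u(x+n\alpha)\prod_{l=0}^{n-1}\frac{\hat c(x+l\alpha)}{|\hat c(x+l\alpha)|}\qquad(n\ge0).
$$
By (11), this is a nonzero solution of a three-term recursion with real coefficients. Moreover, $y_1\overline{y_0}$ is real. So there is a unique unimodular number $g(x)$, measurable in $x$, with $y_n(x)=g(x)\overline{y_n(x)}$ for all $n$. Comparing $x$ with $x+\alpha$ gives
$$
g(x)=\omega(x)g(x+\alpha),\qquad\omega=\hat c/\overline{\hat c}.\tag{12}
$$

The function $\omega$ extends to a smooth circle-valued map of nonzero degree. Indeed, if $\lambda_1+\lambda_3>1$, then $\hat c$ traces an ellipse around $0$, and the degree is $\pm2$. If $\lambda_1+\lambda_3=1$, then with $\xi=e(x+\alpha/2)$,
$$
\hat c=e(\theta)(1+\xi)(\lambda_1+\lambda_3\bar\xi),\qquad
\omega=e(2\theta)\,\xi\,\frac{\lambda_1+\lambda_3\bar\xi}{\lambda_1+\lambda_3\xi}.
$$
Since $|\lambda_1|\ne|\lambda_3|$, this is smooth and has odd degree.

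Such a map cannot satisfy (12), by a classical result of Furstenberg [F]. Here is a proof. Write $\prod_{l<n}\omega(x+l\alpha)=e(\Phi_n(x))$. Then $\Phi_n'/n\to\deg\omega\neq0$ uniformly, and $|\Phi_n''|\le Cn$. Integration by parts gives $\int e(\Phi_n)=O(1/n)$. On the other hand, (12) gives
$$
\int e(\Phi_{q_m})=\int g(x)\overline{g(x+q_m\alpha)}\,dx\to1 .
$$
This contradiction completes the proof of (a).

### Part (b)

Here $Z=\{\pm\varphi-\alpha/2\}$. If $2\theta+\kappa\alpha\in\mathbb Z$, then
$$
\operatorname{dist}(\theta+j\alpha,Z)=\min\big(\|\zeta+j\alpha\|,\ \|\zeta-(j+1-\kappa)\alpha\|\big).
$$
So $\theta$ is resonant exactly when $\zeta\in\mathcal E(\alpha)$, and the first assertion follows from Theorem 1.

For the second assertion, we first show that all eigenvalues are simple. Since $2\lambda_1\ge1$, the function $\hat c$ has a real zero, so $1/|\hat c|\notin L^1$. But $|J_{u,w}|/|\hat c|\in L^1$. Thus the constant $J_{u,w}$ is zero, and likewise $J_{w,w}=0$.

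It follows that the vectors $(\hat u(x+\alpha),\hat u(x))$ and $(\hat w(x+\alpha),\hat w(x))$ lie in the kernel of the same nonzero linear form. They are therefore proportional. By (11), the proportionality factor is invariant under the rotation, hence constant. This proves simplicity.

Now let $\zeta\in\mathbb Z\alpha$. The orbit of $\theta$ meets each zero of $c$ exactly once. So the operator is the direct sum of its restrictions to
$$
\{n\le n_1\},\qquad\{n_1<n\le n_2\},\qquad\{n>n_2\}.
$$
The reflection $S$ permutes the vanishing bonds, so it exchanges the two half-lines. An eigenvalue of either half-line operator would thus be a multiple eigenvalue of the whole operator. Hence only the finite middle block has eigenfunctions, and they span it.

### Part (c)

For $\alpha$ of bounded type there is $A$ with $q_{m+1}\le Aq_m$ and $\|k\alpha\|\ge1/(A|k|)$ for all $k\ne0$. Let $\zeta\in\mathcal E(\alpha)$, and choose $|j_m|\le Rq_m$ with $\|\zeta+j_m\alpha\|=o(1/q_m)$.

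The difference $k=j_{m+1}-j_m$ satisfies $|k|\le R(A+1)q_m$ and $\|k\alpha\|=o(1/q_m)$. So $k=0$ for large $m$. Thus $j_m$ is eventually constant, and $\zeta\in\mathbb Z\alpha$. ∎

## 5. Proof of Theorem 4

For real $\alpha$ and $\varphi\in\mathbb T$, let $H(\alpha,\varphi)$ be the extended Harper operator with $\theta=0$, $\lambda_3=\lambda_1$ and $\lambda_2=-2\lambda_1\cos2\pi\varphi$. Label the bond $(n,n+1)$ by $t=n+\frac12$. Its hopping is
$$
2\lambda_1(\cos2\pi t\alpha-\cos2\pi\varphi).
$$
For positive $s\in\mathbb Z+\frac12$, the bonds $\pm s$ of $H(\alpha,s\alpha)=H(\alpha,-s\alpha)$ vanish. Let $A(\alpha,s)$ be the resulting block on $\{|n|<s\}$. It has dimension $2s$. We extend its eigenvectors by zero.

**Lemma 8.** *Let $p/r$ be a reduced fraction and let $s\in\mathbb Z+\frac12$ with $0<s<r/2$. Every eigenvector of $A(p/r,s)$ is an eigenvector of $A(p/r,r-s)$, and its eigenvalue is simple for both matrices.*

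*Proof.* The operators $H(p/r,sp/r)$ and $H(p/r,(r-s)p/r)$ coincide. Their bond $t$ vanishes exactly when $t\equiv\pm s\pmod r$. Hence
$$
A(p/r,r-s)=A_-\oplus A(p/r,s)\oplus A_+,
$$
where $A_\pm$ acts on $\{s<\pm n<r-s\}$. The middle block has nonzero hopping, so its spectrum is simple.

The resultant of the characteristic polynomials of $A(p/r,s)$ and $A_\pm$ is a polynomial in $\lambda_1$ with algebraic coefficients. It is nonzero at $\lambda_1=0$. Indeed, the matrices are then diagonal, and
$$
\cos(2\pi np/r)\ne\cos(2\pi n'p/r)\qquad\text{for }|n|<s<n'<r-s,
$$
because $0<n'\pm n<r$. So the resultant does not vanish at a transcendental $\lambda_1$. ∎

Simple eigenpairs depend continuously on the matrix. Hence each reduced fraction $p/r$ lies in an open interval $U(p/r)$, of length less than $r^{-3}$, with the following property.

> $(*)$ Let $\alpha\in U(p/r)$ and $s\in\mathbb Z+\frac12$ with $0<s<r/2$. For each normalized eigenpair $(E,u)$ of $A(\alpha,s)$ there is a normalized eigenpair $(E',u')$ of $A(\alpha,r-s)$ with $|E-E'|+\|u-u'\|_{\ell^2}\le1/r$.

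The irrational numbers in $\bigcap_N\bigcup_{r\ge N}\bigcup_pU(p/r)$ form a dense $G_\delta$ set. Fix such an $\alpha$, a positive $s_0\in\mathbb Z+\frac12$, and $\delta>0$.

**Construction of $\varphi$.** We choose reduced fractions $p_k/r_k$ inductively, with $\alpha\in U(p_k/r_k)$ and $r_k>2s_{k-1}$. Put $\varphi_0=s_0\alpha$ and, for $k\geq1$,
$$
s_k=r_k-s_{k-1},\qquad\varphi_k=(-1)^ks_k\alpha\in\mathbb T,\qquad
\eta_k=\min_{t\in\mathbb Z+\frac12,\ |t|<s_k}\|\varphi_k-t\alpha\| .
$$
The numbers $s_k$ increase, and $\eta_k>0$ because $\alpha$ is irrational. At each step the denominator can be taken arbitrarily large, so we may also require
$$
r_1>2/\delta,\qquad r_{k+1}\ge\max(2r_k,\,4/\eta_k).
$$

We have $\|\varphi_k-\varphi_{k-1}\|=\|r_k\alpha\|\le r_k^{-2}$. Hence $\varphi_k$ converges to some $\varphi$, and $\|\varphi-\varphi_k\|\le2/r_{k+1}$. For $k\ge1$ this is at most $\eta_k/2$. Consequently $\varphi\ne\pm t\alpha$ for every $t\in\mathbb Z+\frac12$, and no bond of $H(\alpha,\varphi)$ vanishes.

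**Pure point spectrum.** The operators $H(\alpha,\varphi_k)$ converge in norm to $H(\alpha,\varphi)$, and $A(\alpha,s_k)$ is a direct summand of $H(\alpha,\varphi_k)$.

Start from any normalized eigenpair of $A(\alpha,s_k)$ and apply $(*)$ repeatedly. This produces a Cauchy sequence of eigenpairs. Its limit is an eigenpair of $H(\alpha,\varphi)$, at distance at most $2/r_{k+1}$ from the initial one.

Now take a unit vector supported in $\{|n|<s_k\}$, and expand it in an orthonormal eigenbasis of $A(\alpha,s_k)$. By the Cauchy–Schwarz inequality, its distance from the span of the eigenvectors of $H(\alpha,\varphi)$ is at most
$$
\frac{2\sqrt{2s_k}}{r_{k+1}}\le\frac2{\sqrt{r_{k+1}}}.
$$
Letting $k\to\infty$ shows that the eigenvectors of $H(\alpha,\varphi)$ are complete.

Finally, $\|\varphi-s_0\alpha\|<\delta$, and the points $s_0\alpha$ are dense in $\mathbb T$. So the values of $\varphi$ obtained in this way are dense in $(\frac14,\frac12)$. The corresponding values $\lambda_2=-2\lambda_1\cos2\pi\varphi$ are dense in $(0,2\lambda_1)$. ∎
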